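\documentclass[a4paper]{amsart}

\title[Flat tori and Bianchi permutability]{Flat $n$-tori in
$\mathbb{R}^{2n}$ and Bianchi permutability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{IT}{Immersion Theorem}
\newtheorem*{ET}{Embedding Theorem}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\cone}{\mathcal{U}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\half}{\tfrac{1}{2}}

\begin{document}

\begin{abstract}
We prove that every flat $n$-torus admits a smooth isometric immersion
into $\R^{2n}$. By a theorem of Tompkins, this dimension is the least
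possible. We also show that flat tori close to rectangular ones embed
isometrically in $\R^{2n}$, and that all flat $n$-tori embed
isometrically in $\R^{2n+2}$. The construction is elementary. One step
parallels the description of Bianchi permutability, due to Burstall and
Hertrich-Jeromin, by the null planes of a space of signature $(2,2)$.
\end{abstract}
\maketitle

\section{Introduction}

One of the oldest global results on isometric immersions in higher
codimension is the theorem of Tompkins \cite{Tom39}: a compact flat
$n$-manifold has no smooth isometric immersion into $\R^{2n-1}$. In
$\R^{2n}$ there are examples, since a product of $n$ closed plane curves
is a \emph{rectangular} torus, one whose lattice has an orthogonal
basis. Finite covers of rectangular tori immerse as well. These are
dense among flat tori, but they make up only countably many
$n$-parameter families in a moduli space of dimension $n(n+1)/2$. This
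leaves the following question:
\begin{quote}
{\itshape Does every flat $n$-torus admit a smooth isometric immersion
into $\R^{2n}$?}
\end{quote}
It is a basic case of the problem of deciding how far below the generic
dimension special metrics can be realised, for which see Gromov
\cite{Gro86,Gro17}.

For $n=2$ the answer is yes, because Pinkall's Hopf tori \cite{Pin85}
realise every flat $2$-torus in a round $3$-sphere. A recent preprint
\cite{OAI26} goes further and immerses every closed Riemannian surface
isometrically in $\R^4$. In that dimension, however, one solves three
equations for four unknown functions. In general there are $n(n+1)/2$
equations for $2n$ functions, so the system is determined for $n=3$ and
overdetermined for $n\geq4$.

For $n\geq3$, the only bounds known to us that apply to all flat tori
are quadratic in $n$. The refinements of Nash's theorem \cite{Nas56} by
Gromov \cite{Gro86} and G\"unther \cite{Gun90} need about $n^2/2$
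dimensions, and a homogeneous immersion of a generic flat torus needs at
least $n(n+1)$ (see Section~\ref{sec:example}). There is a rich local
theory of flat submanifolds in low codimension, going back to Cartan
\cite{Car19}, and many examples can be produced by soliton methods
\cite{FerPed96} or by Ribaucour transformations
\cite{DajToj02,DFT07}. The difficulty is to make such examples close up
with a prescribed lattice.

We shall answer the question in all dimensions.
\begin{IT}
Every flat $n$-torus admits a $C^\infty$ isometric immersion into
$\R^{2n}$.
\end{IT}
The same construction also gives embeddings.
\begin{ET}
Every flat $n$-torus sufficiently close to a given rectangular one
admits a $C^\infty$ isometric embedding into $\R^{2n}$. Every flat
$n$-torus admits a $C^\infty$ isometric embedding into $\R^{2n+2}$.
\end{ET}

The key step has a parallel in Burstall--Hertrich-Jeromin \cite{BurHer06}.
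They show that a Bianchi quadrilateral of Ribaucour transforms spans a
flat bundle of signature $(2,2)$, and that all the parallel null planes
of this bundle are Legendre maps. These planes form two projective
lines, the \emph{Demoulin families}. A similar configuration arises for a
pair of developable ridges that cross on a flat surface in $\R^4$. Each
ridge contributes a plane of signature $(1,1)$. Four null planes in the
sum leave the ridges independent of each other. The remaining members
of the Demoulin families couple them, so that each ridge leaves the
crossing with a new shape, given by an exact formula. Three such
crossings can be arranged so that both ridges close up around a
$2$-torus while its lattice is sheared.

Two devices are borrowed. One is the classical passage from a
pair of isometric immersions to their sum and difference, see
\cite{Pog73}. The other, used by Nash \cite{Nas56}, is to let
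perturbations with disjoint supports share a coordinate of the target.
Since our ridges occupy narrow strips, this lets us perform all
$n(n-1)/2$ shears of an $n$-torus with only $n$ normal directions.

The paper is organised as follows. Section~\ref{sec:vk} introduces a
homogeneous version of the flatness condition and its developable
solutions. In Section~\ref{sec:perm} we use a Demoulin family to couple
two developable solutions. Section~\ref{sec:shear} assembles the
resulting crossings into a shear of the $2$-torus. Both theorems are
deduced in Section~\ref{sec:tori}, and Section~\ref{sec:example}
illustrates the results and the construction.

\begin{rem}
Our immersions use cut-off functions and are not real analytic. We do
not decide whether analytic ones always exist in $\R^{2n}$, nor whether
every flat $n$-torus \emph{embeds} isometrically there.
\end{rem}

\section{Von K\'arm\'an maps}
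\label{sec:vk}

All maps are smooth and all products of $1$-forms are symmetric. We
write $p$ for the position vector of $\R^n$.

\begin{defn}
A map $z$ from an open subset of $\R^n$ to $\R^k$ is a \emph{von
K\'arm\'an map} if, near each point, there is an $\R^n$-valued map $q$
with
\begin{equation}
\label{eq:vk}
|\d z|^2=2\,\d p\cdot\d q.
\end{equation}
\end{defn}

The name comes from plate theory, where \eqref{eq:vk} expresses the
vanishing of the von K\'arm\'an strain. Its relevance here is that it
can be rewritten as
\begin{equation}
\label{eq:sumdiff}
|\d z|^2+\half|\d(q-p)|^2=\half|\d(q+p)|^2.
\end{equation}
Thus $\bigl(z,(q-p)/\sqrt2\bigr)$ is a flat immersion wherever $q+p$ is
a local diffeomorphism.

The definition is local and invariant under translations, so it makes
sense on a torus. Until the end of Section~\ref{sec:shear} we take
$n=2$ and $p=(x,y)$. We fix $\ell\geq4$ and put
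\begin{equation*}
L=2\ell,\qquad \Sigma=[-\ell,\ell]^2,\qquad
\Sigma'=(-\ell-1,\ell+1)^2.
\end{equation*}

\begin{lemma}
\label{lem:mean}
Let $z$ be a von K\'arm\'an map on $\R^2/L\ZZ^2$. Write
\begin{equation*}
h=|\d z|^2=h_{11}\d x^2+2h_{12}\d x\,\d y+h_{22}\d y^2,
\end{equation*}
and let $\bar h$ be the constant form whose coefficients are the mean
values of those of $h$.
\begin{enumerate}
\item[(i)] There is a map $q:\R^2/L\ZZ^2\to\R^2$ with
$h=\bar h+2\,\d p\cdot\d q$.
\item[(ii)] If $h_{12}$ vanishes at the corners of $\Sigma$, then
\begin{equation*}
L\bar h_{12}=
\int_{-\ell}^{\ell}\bigl(h_{12}+\half x\,\partial_yh_{11}\bigr)
\big|_{y=-\ell}\,\d x+
\int_{-\ell}^{\ell}\bigl(h_{12}+\half y\,\partial_xh_{22}\bigr)
\big|_{x=-\ell}\,\d y.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
Equation \eqref{eq:vk} implies
$\partial_y^2h_{11}-2\partial_x\partial_yh_{12}+\partial_x^2h_{22}=0$.
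Expand $h=\sum_k h_ke^{ik\cdot p}$ in a Fourier series. For $k\neq0$,
the equation says that the quadratic form $h_k$ vanishes on the line
$k^\perp$. Hence $h_k=2(ik\cdot\d p)(q_k\cdot\d p)$ for a unique vector
$q_k$, and $|q_k|\leq C|h_k|/|k|$. The series
$q=\sum_{k\neq0}q_ke^{ik\cdot p}$ is real and smooth, and proves (i).

By (i), the first integrand in (ii) equals
$\bar h_{12}+\partial_x(q_2+x\,\partial_yq_1)$. Its integral is therefore
$L(\bar h_{12}+\partial_yq_1)$, evaluated at a corner. In the same way,
the second integral is $L(\bar h_{12}+\partial_xq_2)$. At a corner we
have $\bar h_{12}+\partial_yq_1+\partial_xq_2=h_{12}=0$, so the sum is
$L\bar h_{12}$.
\end{proof}

We call $\bar h_{12}$ the \emph{shear} of $z$.

Our building blocks are the envelopes of one-parameter families of
affine functions. For these, \eqref{eq:vk} is solved by a quadrature.

\begin{lemma}
\label{lem:env}
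Let $F(s,w)=Z(s)+\gamma(s)\cdot w$, where $Z:\R\to\R$ and
$\gamma:\R\to\R^m$ have compact support. Suppose that $s$ and $w$ are
functions on some manifold with $\partial_sF(s,w)=0$. Then
\begin{equation*}
z=F(s,w),\qquad
w^*=\int_{-\infty}^{s}\gamma(\sigma)\,\partial_sF(\sigma,w)\,\d\sigma
\end{equation*}
satisfy $\d z=\gamma(s)\cdot\d w$ and $\d z^2=2\,\d w\cdot\d w^*$.
\end{lemma}
\begin{proof}
In both $\d z$ and $\d w^*$, the coefficient of $\d s$ is a multiple of
$\partial_sF(s,w)$ and so vanishes. This gives the first formula, and
also
\begin{equation*}
2\,\d w\cdot\d w^*=\int_{-\infty}^s
2\bigl(\gamma(\sigma)\cdot\d w\bigr)
\bigl(\gamma'(\sigma)\cdot\d w\bigr)\,\d\sigma
=\bigl(\gamma(s)\cdot\d w\bigr)^2.\qedhere
\end{equation*}
\end{proof}

We only need envelopes close to one fixed profile. Choose
$\phi\in C_c^\infty(-3,3)$ with
\begin{equation*}
\phi(s)=\half s^2\quad\text{for }|s|\leq2.
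\end{equation*}
Let $\Aff$ be the $3$-dimensional space of affine functions of $p$. For
$A\in C_c^\infty\bigl((-2,2),\Aff\bigr)$, we write $A(s,p)$ for the value
of $A(s)$ at $p$, and denote $s$-derivatives by primes. Since
$\phi''=1$ on the support of $A$,
\begin{equation}
\label{eq:crit}
\partial_s\bigl(\phi(s)+\phi'(s)(x-s)+A(s,p)\bigr)
=\phi''(s)\bigl(x-s+A'(s,p)\bigr).
\end{equation}
If $|A''|\leq\half$ on $\R\times\Sigma'$, then the equation
\begin{equation}
\label{eq:s}
s=x+A'(s,p)
\end{equation}
has a unique solution $s=s(p)$ for each $p\in\Sigma'$, and this solution
is smooth.

\begin{defn}
The \emph{vertical ridge} with datum $A$ is the function
\begin{equation*}
X[A]=\phi(s)+\phi'(s)(x-s)+A(s,p)
\end{equation*}
on $\Sigma'$, where $s$ solves \eqref{eq:s}. Likewise, the
\emph{horizontal ridge} with datum $B$ is
\begin{equation*}
Y[B]=\phi(t)+\phi'(t)(y-t)+B(t,p),\quad\text{where } t=y+B'(t,p).
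\end{equation*}
\end{defn}

If $x$ is not in the support of $A$, then $s=x$ by uniqueness and
$X[A]=\phi(x)$. The same holds for horizontal ridges. By
Lemma~\ref{lem:env}, any pair $(X[A],Y[B])$ is a von K\'arm\'an map. In
such a pair the two ridges cross without affecting each other.

\section{Permutability}
\label{sec:perm}

We now make the ridges interact. Put
\begin{equation*}
J_-=(-2,-1),\qquad J_+=(1,2),
\end{equation*}
and let $I,J\in\set{J_-,J_+}$. Take data $A$ and $B$ with compact
supports in $I$ and $J$ respectively, and real functions
$U\in C_c^\infty(I)$, $W\in C_c^\infty(J)$. We give each ridge one
auxiliary variable:
\begin{align*}
F_1(s,p,\xi)&=\phi(s)+\phi'(s)(x-s)+A(s,p)+U(s)\,\xi,\\
F_2(t,p,\eta)&=\phi(t)+\phi'(t)(y-t)+B(t,p)+W(t)\,\eta.
\end{align*}
Suppose that $s,t,\xi,\eta$ are functions of $p$ such that
\begin{equation}
\label{eq:st}
s=x+A'(s,p)+U'(s)\,\xi,\qquad t=y+B'(t,p)+W'(t)\,\eta,
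\end{equation}
and put $z_1=F_1(s,p,\xi)$, $z_2=F_2(t,p,\eta)$. As in \eqref{eq:crit},
we have $\partial_sF_1=\partial_tF_2=0$. We may therefore apply
Lemma~\ref{lem:env} with $w=(p,\xi)$ and with $w=(p,\eta)$. Adding the
results gives
\begin{equation}
\label{eq:extended}
\d z_1^2+\d z_2^2=2\,\d p\cdot\d q+2\,\d\xi\,\d\xi^*+2\,\d\eta\,\d\eta^*,
\end{equation}
where $q$ is the sum of the $p$-components of the two maps $w^*$, and
\begin{equation}
\label{eq:star}
\begin{split}
\xi^*&=\int_{-\infty}^sU(\sigma)
\bigl(x-\sigma+A'(\sigma,p)+U'(\sigma)\,\xi\bigr)\,\d\sigma,\\
\eta^*&=\int_{-\infty}^tW(\tau)
\bigl(y-\tau+B'(\tau,p)+W'(\tau)\,\eta\bigr)\,\d\tau.
\end{split}
\end{equation}

Let $V$ be the space of quadruples $(\xi,\xi^*,\eta,\eta^*)$ with the
form $2\xi\xi^*+2\eta\eta^*$, of signature $(2,2)$. From
\eqref{eq:extended} we read off:

\begin{lemma}
\label{lem:null}
If \eqref{eq:st} holds and $(\xi,\xi^*,\eta,\eta^*)$ takes values in a
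fixed null plane of $V$, then $(z_1,z_2)$ is a von K\'arm\'an map.
\end{lemma}

This is the configuration of \cite[\S3]{BurHer06}. The four planes on
which one of $\xi,\xi^*$ and one of $\eta,\eta^*$ vanish are the
vertices of a Bianchi quadrilateral. The plane $\xi=\eta=0$ returns the
pair $(X[A],Y[B])$, and the Demoulin family through it consists of the
planes
\begin{equation}
\label{eq:demoulin}
\xi=\lambda\eta^*,\qquad\eta=-\lambda\xi^*,\qquad\lambda\in\R P^1.
\end{equation}
We use the member $\lambda=1$. To describe its effect, introduce the
affine functions
\begin{align*}
\pair{U,A}_x&=\int U(\sigma)\bigl(x-\sigma+A'(\sigma,p)\bigr)\,\d\sigma,\\
\pair{W,B}_y&=\int W(\tau)\bigl(y-\tau+B'(\tau,p)\bigr)\,\d\tau,
\end{align*}
and the new data
\begin{equation}
\label{eq:out}
\hat A=A+U\pair{W,B}_y,\qquad \hat B=B-W\pair{U,A}_x.
\end{equation}

\begin{prop}
\label{prop:cross}
If $A,B,U,W$ are sufficiently small in the $C^2$-norm, depending on
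$\ell$, then there is a von K\'arm\'an map $(z_1,z_2):\Sigma'\to\R^2$
such that
\begin{equation*}
z_1=\begin{cases}
\phi(x)&\text{if }x\notin I,\\
X[A]&\text{if }y\leq\inf J,\\
X[\hat A]&\text{if }y\geq\sup J,
\end{cases}
\qquad
z_2=\begin{cases}
\phi(y)&\text{if }y\notin J,\\
Y[B]&\text{if }x\leq\inf I,\\
Y[\hat B]&\text{if }x\geq\sup I.
\end{cases}
\end{equation*}
\end{prop}
\begin{proof}
For fixed $p\in\Sigma'$, the equations \eqref{eq:st} together with
$\xi=\eta^*$ and $\eta=-\xi^*$ form a fixed point problem for
$(s,t,\xi,\eta)\in\R^2\times[-1,1]^2$. Suppose the data have $C^2$-norm
at most $\delta\leq1$. Then $\xi^*$, $\eta^*$ and all first derivatives
of the four right-hand sides with respect to $(s,t,\xi,\eta)$ are
$O(\delta)$, uniformly in $p$. For small $\delta$ we thus have a
contraction into $\R^2\times[-\half,\half]^2$. Its fixed point depends
smoothly on $p$ by the implicit function theorem, and
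Lemma~\ref{lem:null} yields a von K\'arm\'an map $(z_1,z_2)$.

For given $p$, $\xi$ and $\eta$, each equation in \eqref{eq:st} has only
one solution. If $x\notin I$, it follows that $s=x$ and so
$z_1=\phi(x)$. Similarly, $t=y$ if $y\notin J$.

If $y\leq\inf J$, then \eqref{eq:star} gives $\xi=\eta^*=0$, so that
$z_1=X[A]$. If $y\geq\sup J$, the integral for $\eta^*$ extends over all
of $J$. As $\int WW'=0$, we get $\xi=\pair{W,B}_y$. The first equation
of \eqref{eq:st} is then \eqref{eq:s} for $\hat A$, so that
$z_1=X[\hat A]$. The assertions about $z_2$ follow in the same way from
$\eta=-\xi^*$.
\end{proof}

We call this map a \emph{crossing}. The ridges enter from the south and
the west with data $A$ and $B$, and leave to the north and the east with
data $\hat A$ and $\hat B$.

\begin{rem}
Although we shall not use it, the link with Ribaucour transformations
can be made explicit. Put $w=(p,\xi,\eta)$, write
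$F_i=Z_i+\gamma_i\cdot w$, and set
\begin{equation*}
Z=(Z_1,Z_2,0,0),\qquad
\Gamma w=(\gamma_1\cdot w,\gamma_2\cdot w,-\sqrt2\,p).
\end{equation*}
Consider the flat surface of \eqref{eq:sumdiff}, with Euclidean
coordinates $u=(q+p)/\sqrt2$. Solving the linear equations
\eqref{eq:demoulin} expresses it, where $\Omega$ is invertible, as
\begin{equation*}
\bigl(Z-\Gamma\Omega^{-1}\psi\bigr)
+\bigl(1-\Gamma\Omega^{-1}\Gamma^T\bigr)(0,u).
\end{equation*}
Here $\d\psi=\Gamma^T\d Z$, $\d\Omega=\Gamma^T\d\Gamma$ and
$\Omega+\Omega^T=\Gamma^T\Gamma$, and $1/\lambda$ is a skew constant of
integration in $\Omega$. The first term is the formula of
\cite{LiuMan98,DFT07} for an iterated Ribaucour transform of the planar
net $Z$. Our surface is the evolute of this transform.
\end{rem}

\section{A shear of the $2$-torus}
\label{sec:shear}

The pair $(\phi(x),\phi(y))$ defines a von K\'arm\'an map on
$\R^2/L\ZZ^2$ with zero shear. We now perturb it, keeping its components
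in the same two strips, so that the shear becomes positive.

\begin{thm}
\label{thm:shear}
For every $\ell\geq4$ there is a von K\'arm\'an map
$\zeta=(\zeta_1,\zeta_2)$ on $\R^2/L\ZZ^2$ such that:
\begin{enumerate}
\item[(i)] $\zeta_1=0$ for $3\leq|x|\leq\ell$, and $\zeta_2=0$ for
$3\leq|y|\leq\ell$;
\item[(ii)] the shear of $\zeta$ is positive.
\end{enumerate}
\end{thm}

The plan is to tilt some rulings of the vertical ridge. They must then
be moved sideways at a crossing in order to close up, and by
\eqref{eq:out} this alters the horizontal ridge. We arrange that the
total alteration merely relabels the tangent planes of that ridge.

\begin{proof}
Choose $\chi_\pm\in C_c^\infty(J_\pm)$ with integral $1$, and put
$\alpha=\chi_-''$, $\beta=\chi_+'$. Then
\begin{equation}
\label{eq:moments}
\int\alpha=\int s\alpha=0,\quad\int s^2\alpha=2,\qquad
\int\beta=0,\quad\int s\beta=-1.
\end{equation}
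In particular, $\int\alpha'=\int s\alpha'=0$. Let
$\kappa=\int(\alpha')^2>0$ and, for small $\varepsilon>0$, set
\begin{equation*}
v=\varepsilon^4\alpha,\qquad
m=\int t\bigl(tv+\half v^2\bigr)\,\d t,\qquad c=\frac mL.
\end{equation*}
By \eqref{eq:moments}, $m=2\varepsilon^4+O(\varepsilon^8)$, so $c>0$.

Cut $\Sigma$ into four quadrants along the axes. On each quadrant we use
a crossing, with the following data:
\begin{equation*}
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cc|cc|cc}
 & I & J & A & B & U & W\\ \hline
\mathrm{SW} & J_- & J_- & \varepsilon^2\alpha\,y & 0 &
 \varepsilon\alpha' & -\varepsilon\alpha/\kappa\\
\mathrm{SE} & J_+ & J_- & c\beta\,y & v\,y &
 \varepsilon\beta & (tv+\half v^2)/\varepsilon\\
\mathrm{NW} & J_- & J_+ & \varepsilon^2\alpha\,y & 0 &
 -L\varepsilon\alpha & \varepsilon\beta\\
\mathrm{NE} & J_+ & J_+ & c\beta\cdot(y-L) & 0 & 0 & 0
\end{array}
\end{equation*}
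The functions $\alpha,\beta,v$ are evaluated at $s$ in $A$ and $U$, and
at $t$ in $B$ and $W$. All entries are $O(\varepsilon)$ in $C^2$, so
Proposition~\ref{prop:cross} applies once $\varepsilon$ is small.

We compute the outgoing data. Every pairing follows at once from
\eqref{eq:moments} and $\int\alpha\alpha'=\int\beta\beta'=0$, except for
$\pair{W,B}_y$ in the south-east. There we use
\begin{equation*}
\int\bigl(tv+\half v^2\bigr)(1+v')\,\d t
=\int tv\,\d t+\int\bigl(\half tv^2+\tfrac16v^3\bigr)'\,\d t=0
\end{equation*}
to get
\begin{equation*}
\pair{W,B}_y=\frac1\varepsilon\int\bigl(tv+\half v^2\bigr)
\bigl((1+v')y-t\bigr)\,\d t=-\frac m\varepsilon.
\end{equation*}
The results are:
\begin{equation*}
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cc|cc}
 & \pair{U,A}_x & \pair{W,B}_y & \hat A & \hat B\\ \hline
\mathrm{SW} & \varepsilon^3\kappa\,y & 0 &
 \varepsilon^2\alpha\,y & v\,y\\
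\mathrm{SE} & \varepsilon & -m/\varepsilon &
 c\beta\cdot(y-L) & v\,y-tv-\half v^2\\
\mathrm{NW} & 0 & \varepsilon &
 \varepsilon^2\alpha\cdot(y-L) & 0\\
\mathrm{NE} & 0 & 0 & c\beta\cdot(y-L) & 0
\end{array}
\end{equation*}

The datum $\hat A$ of each southern quadrant is the datum $A$ of the
quadrant above it. By Proposition~\ref{prop:cross}, the two crossings
therefore agree on $|y|<1$. Likewise, $\hat B$ of each western quadrant
is $B$ of its eastern neighbour, so those crossings agree on $|x|<1$.
We obtain a von K\'arm\'an map $\zeta$ on a neighbourhood of $\Sigma$,
and it satisfies (i).

Next we show that $\zeta$ is periodic. Near the western edge,
$\zeta=(0,\phi(y))$. The same holds near the eastern edge, provided that
$Y[\hat B]=\phi(y)$ in the south-east. This is clear for $y\notin J_-$.
For $y\in J_-$ we have $t\in J_-$, and the equation $t=y+\hat B'(t,p)$
reads
\begin{equation*}
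\bigl(1+v'(t)\bigr)\bigl(y-t-v(t)\bigr)=0.
\end{equation*}
Hence $t+v=y$, and
\begin{equation*}
Y[\hat B]=(t+v)y-\half(t+v)^2=\half y^2=\phi(y),
\end{equation*}
as required. Now put $b=\varepsilon^2\alpha+c\beta$. Near the southern
edge, $\zeta=(X[b\,y],0)$. Near the northern edge,
$\zeta=(X[b\cdot(y-L)],0)$. These two maps differ by the translation
$y\mapsto y-L$. Thus $\zeta$ descends to a smooth map on $\R^2/L\ZZ^2$.

Finally we compute the shear from Lemma~\ref{lem:mean}(ii), which applies
because $\zeta$ vanishes near the corners. Near the western edge,
$h=\phi'(y)^2\d y^2$, so the second integral is zero. Near the southern
edge, Lemma~\ref{lem:env} and \eqref{eq:s} give
\begin{equation*}
\d\zeta_1=\phi'(s)\,\d x+b(s)\,\d y,\qquad x=s-b'(s)\,y,\qquad
\partial_ys=\frac{b'}{1-b''y}.
\end{equation*}
Since $\phi'(s)=s$ on the support of $b$, we find $h_{12}=sb$ and
$\half\partial_yh_{11}=s\,\partial_ys$. Changing the variable of
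integration from $x$ to $s$, with $y=-\ell$, we obtain
\begin{align*}
L\bar h_{12}
&=\int\bigl(sb\,(1-b''y)+(s-b'y)\,sb'\bigr)\,\d s\\
&=\int(sb+s^2b')\,\d s-y\int s\,(bb')'\,\d s
=-\int sb\,\d s=c>0.\qedhere
\end{align*}
\end{proof}

\section{From von K\'arm\'an maps to flat tori}
\label{sec:tori}

Let $n\geq2$; the case $n=1$ is trivial. We identify symmetric matrices
with constant quadratic forms in $\d p$. For $G$ positive definite, let
$T_G$ be $\R^n/\ZZ^n$ with the metric $G$. Every flat torus is isometric
to some $T_G$, and diagonal matrices give the rectangular tori.

Take $L=28(n+1)$. Let $\zeta$ be the map of Theorem~\ref{thm:shear} for
this period, and let $\mu>0$ be its shear. We begin by superposing one
copy of $\zeta$ for each pair of coordinates.

\begin{lemma}
\label{lem:super}
For any real numbers $e=(e_{ij})_{i<j}$, there are maps
$z,q:\R^n/L\ZZ^n\to\R^n$ and a constant symmetric matrix $H$ such that:
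\begin{enumerate}
\item[(i)] $|\d z|^2=H+2\,\d p\cdot\d q$;
\item[(ii)] $H_{ij}=e_{ij}$ for $i<j$;
\item[(iii)] $z_i$ is supported in $\set{4\leq p_i\leq7n+3}$;
\item[(iv)] $|H|$, $\|q\|_{C^1}$ and $\|z\|_{C^0}^2$ are at most $C|e|$,
with $C$ independent of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i<j$, choose $\sigma_{ij}=\pm1$ with $e_{ij}=\sigma_{ij}|e_{ij}|$
and define two functions by
\begin{equation*}
(z_{ij},z_{ji})(p)=\sqrt{|e_{ij}|/\mu}\;
\zeta\bigl(p_i-7j,\;\sigma_{ij}(p_j-7i)\bigr).
\end{equation*}
Put $z_i=\sum_{j\neq i}z_{ij}$. For all $j\neq i$, the function $z_{ij}$
is supported where $|p_i-7j|\leq3$ modulo $L$. This proves (iii). It
also shows that the summands of $z_i$ have disjoint supports, so that
\begin{equation*}
|\d z|^2=\sum_{i<j}\bigl(\d z_{ij}^2+\d z_{ji}^2\bigr).
\end{equation*}
By Lemma~\ref{lem:mean}(i), the term with index $(i,j)$ equals
$H^{ij}+2\,\d p\cdot\d q^{ij}$. Here $q^{ij}$ is periodic, and $H^{ij}$
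is a constant form in $\d p_i,\d p_j$ with off-diagonal entry $e_{ij}$.
Both are $|e_{ij}|$ times an object that depends only on $i$, $j$ and
$\sigma_{ij}$. Summing gives (i), (ii) and (iv).
\end{proof}

\begin{thm}
\label{thm:open}
There is an open cone $\cone$ of positive definite matrices, containing
all the diagonal ones, such that $T_G$ embeds isometrically in $\R^{2n}$
for every $G\in\cone$.
\end{thm}
\begin{proof}
Embeddability is invariant under scaling. It is therefore enough to
embed $\R^n/L\ZZ^n$ with the metric $G$, for all $G$ sufficiently close
to a given positive diagonal matrix $G_0$.

Apply Lemma~\ref{lem:super} with $e_{ij}=G_{ij}$. Then $G-H$ is diagonal
and close to $G_0$, so we may define positive definite matrices
\begin{equation*}
S=\sqrt G,\qquad D=\sqrt{G-H}=\mathrm{diag}(D_1,\dots,D_n).
\end{equation*}
Set
\begin{equation*}
r=(S+D)^{-1}q,\qquad u=p+S^{-1}r,\qquad\theta=p-D^{-1}r.
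\end{equation*}
The map $r$ is periodic and tends to zero in $C^1$ as $G\to G_0$. Hence
we may assume that $u$ and $\theta$ are diffeomorphisms of
$\R^n/L\ZZ^n$ and that $|\theta_i-p_i|\leq1$. Since $S$ and $D$ are
symmetric,
\begin{equation}
\label{eq:balance}
|S\,\d u|^2-|D\,\d\theta|^2=H+2\,\d p\cdot(S+D)\,\d r=|\d z|^2.
\end{equation}

Choose a smooth embedded closed curve $k:\R/L\ZZ\to\R^2$ of unit speed
that is a straight segment on $[0,L/4]=[0,7n+7]$. Let $\nu$ be its unit
normal. Define $f=(f_1,\dots,f_n):\R^n/L\ZZ^n\to(\R^2)^n$ by
\begin{equation*}
f_i=D_i\,k(\theta_i)+z_i\,\nu(\theta_i).
\end{equation*}
On the support of $z_i$ we have $3\leq\theta_i\leq7n+4$, and $\nu$ is
constant there. Thus
\begin{equation*}
\d f_i=D_i\,k'(\theta_i)\,\d\theta_i+\nu(\theta_i)\,\d z_i
\end{equation*}
everywhere. Together with \eqref{eq:balance}, this gives
\begin{equation*}
|\d f|^2=|D\,\d\theta|^2+|\d z|^2=|S\,\d u|^2=u^*G.
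\end{equation*}
So $f\circ u^{-1}$ is an isometric immersion for the metric $G$.

For $G$ close to $G_0$, Lemma~\ref{lem:super}(iv) shows that $|z_i|/D_i$
is less than the radius of an embedded tubular neighbourhood of $k$.
Then $f_i$ determines $\theta_i$, and so $f$ is injective.
\end{proof}

The lattices in $\cone$ now yield all others by passing to covers.

\begin{lemma}
\label{lem:cover}
For every positive definite $G$, there is a non-singular integer matrix
$R$ such that $R^{-T}GR^{-1}\in\cone$ and $\ZZ^n/R\ZZ^n$ is cyclic.
\end{lemma}
\begin{proof}
The invertible real matrices $R$ with $R^{-T}GR^{-1}\in\cone$ form an
open cone containing $\sqrt G$. This cone contains a rational matrix,
and hence an integer matrix $R_0$. Write $R_0=P\Delta Q$ in Smith normal
form, with $P,Q\in\mathrm{GL}(n,\ZZ)$ and $\Delta$ diagonal. Let $E$
have entries $1$ just above the diagonal and $0$ elsewhere. For a large
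integer $N$, the matrix $R=P(N\Delta+E)Q$ still lies in the cone.
Deleting the first column and last row of $N\Delta+E$ leaves a
triangular matrix of determinant $1$. So the first $n-1$ invariant
factors of $R$ equal $1$, and its cokernel is cyclic.
\end{proof}

\begin{proof}[Proof of the Immersion Theorem]
Take $R$ as in Lemma~\ref{lem:cover} and put $G'=R^{-T}GR^{-1}$. The map
$p\mapsto Rp$ is a locally isometric covering $T_G\to T_{G'}$. Compose
it with the embedding of $T_{G'}$ given by Theorem~\ref{thm:open}.
\end{proof}

\begin{proof}[Proof of the Embedding Theorem]
The first assertion is Theorem~\ref{thm:open}. For the second, take $R$
as before. The kernel $R^{-1}\ZZ^n/\ZZ^n$ of the covering is cyclic and
so has an injective character. This extends to a character
$p\mapsto e^{2\pi i\,a\cdot p}$ of $\R^n/\ZZ^n$, with $a\in\ZZ^n$. Since
$\cone$ is open,
\begin{equation*}
G''=R^{-T}\bigl(G-4\pi^2\delta^2aa^T\bigr)R^{-1}
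\end{equation*}
lies in $\cone$ for small $\delta>0$. Let $f$ be an isometric embedding
of $T_{G''}$ in $\R^{2n}$. Then
\begin{equation*}
p\mapsto\bigl(f(Rp),\,\delta e^{2\pi i\,a\cdot p}\bigr)
\in\R^{2n}\times\mathbb{C}
\end{equation*}
is injective on $\R^n/\ZZ^n$ and induces the metric $G$.
\end{proof}

\section{Examples}
\label{sec:example}

\subsection{Generic tori}
Suppose that the $n(n+1)/2$ entries $G_{ij}$, $i\leq j$, are linearly
independent over $\QQ$, as they are for almost every $G$. Up to a rigid
motion, a homogeneous isometric immersion of $T_G$, that is, one
equivariant for its translations, has the form
\begin{equation*}
p\mapsto\bigl(\rho_1e^{2\pi i\,a_1\cdot p},\dots,
\rho_Ne^{2\pi i\,a_N\cdot p}\bigr),\qquad a_k\in\ZZ^n,\quad\rho_k>0.
\end{equation*}
Then $G=4\pi^2\sum_k\rho_k^2\,a_ka_k^T$, so the entries of $G$ lie in
the rational span of $N$ numbers. This forces $2N\geq n(n+1)$. In
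particular, $T_G$ covers no rectangular torus when $n\geq2$. A generic
flat $4$-torus, for instance, needs $\R^{20}$ to be immersed
homogeneously, yet it immerses isometrically in $\R^8$.

\subsection{The shear to leading order}
The exact computation in Section~\ref{sec:shear} gave
$\int_\Sigma h_{12}=Lc=m$ from data on the boundary of $\Sigma$. Its
leading term can also be found from the interior, which shows where the
shear is created.

Write $\zeta=(\phi(x)+w_1,\phi(y)+w_2)$. Expanding the crossings in
$\varepsilon$ gives
\begin{align*}
w_1&=\varepsilon^2\bigl(\alpha(x)g(y)
-\kappa^{-1}\alpha'(x)\chi_-(y)\bigr)+O(\varepsilon^3),\\
w_2&=\varepsilon^2\bigl(\kappa^{-1}\chi_-'(x)\alpha(y)
+L\chi_-(x)\beta(y)\bigr)+O(\varepsilon^3),
\end{align*}
where $g(y)=y-L\int_{-\infty}^y\chi_+$ extends from $[-\ell,\ell]$ to a
smooth periodic function. The terms of $h_{12}$ that are linear in
$w_1,w_2$ integrate to zero by periodicity. At order $\varepsilon^4$,
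the only contribution comes from the product of the two summands of
$w_1$:
\begin{equation*}
\int_\Sigma h_{12}
=\varepsilon^4\int\bigl(\chi_-g'-\chi_-'g\bigr)\,\d y+O(\varepsilon^5)
=2\varepsilon^4+O(\varepsilon^5).
\end{equation*}
This agrees with $m=2\varepsilon^4+O(\varepsilon^8)$. To leading order,
the shear arises in the south-western crossing, and the other crossings
serve to close up the ridges.

\end{document}
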